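\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[mathscr]{eucal}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\McN}{\mathscr M}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ehr}{ehr}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\SL}{SL}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}

\title[Lattice polytopes and projective unital $\ell$-groups]
{Lattice polytopes and the isomorphism problem for projective
unital lattice-ordered abelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The piecewise linear functions with integer coefficients on a rational
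polyhedron $P$ form a {\it unital $\ell$-group} $\McN(P)$, which is
projective when $P$ is a lattice polytope.

We prove that two lattice polytopes, of any dimension, have isomorphic
unital $\ell$-groups if and only if they have the same Ehrhart polynomial.
Thus Ehrhart-equivalent lattice polytopes are always related by a piecewise
unimodular homeomorphism. This extends Greenberg's theorem on polygons to
all dimensions and disproves a conjecture of Kantor. The result holds for
all PL balls triangulated by lattice simplexes, and so determines the
lattice polyhedra whose MV-algebra is free.
\end{abstract}

\maketitle

\section{Introduction}

A {\it unital $\ell$-group} $(G,u)$ consists of a lattice-ordered abelian
group $G$ and an element $u\geq0$ whose multiples are cofinal in $G$.
Up to isomorphism, the finitely presented ones are the groups $\McN(P)$ of
continuous piecewise linear (PL) functions with integer coefficients on a
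rational polyhedron $P$, with the constant $1$ as unit. One has
$\McN(P)\cong\McN(Q)$ exactly when $P$ and $Q$ are {\it $\Z$-homeomorphic},
that is, related by a PL homeomorphism whose linear pieces, and those of
its inverse, have integer coefficients \cite[Chapter~3]{Mu11}.

Completing the work begun in \cite{CM}, Cabrer \cite{Cab} showed that
$\McN(P)$ is projective precisely when $P$ is contractible, has an integer
point and is strongly regular. Call $P\subseteq\R^d$ a {\it lattice
polyhedron} if it has a triangulation with integer vertices. For such $P$
the last two conditions are automatic. In particular every (convex) lattice
polytope defines a projective unital $\ell$-group. It remains to know when
two of these projectives are isomorphic, and which of them are {\it free},
that is, isomorphic to some $\McN([0,1]^n)$.

There is one evident invariant. The Ehrhart polynomial
\[
\ehr_P(m)=\#\bigl(P\cap\tfrac1m\Z^d\bigr)\qquad(m=1,2,\ldots)
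\]
counts the unital $\ell$-homomorphisms $\McN(P)\to(\Z,m)$. We prove that
there is no other.

\begin{theorem}\label{Thm:Main}
Let $P$ and $Q$ be lattice polytopes or, more generally, lattice polyhedra
that are PL balls. Then $P$ and $Q$ are $\Z$-homeomorphic if and only if
$\ehr_P=\ehr_Q$.
\end{theorem}

For polygons this is a theorem of Greenberg \cite{Gre}. Kantor conjectured
that it fails in higher dimensions (\cite[p.~212]{Kan}; we follow the
formulation in \cite[\S1.2]{EHS}). Haase and McAllister \cite{HM} asked the
weaker question whether $\ehr_P=\ehr_Q$ yields a piecewise unimodular
{\it bijection}, not required to be continuous. For lattice polytopes this
was answered positively by Erbe, Haase and Santos \cite{EHS} in dimension
three, and recently by Liu, Tang and Tao \cite{LTT} in all dimensions.
A discontinuous bijection does not induce a map of $\ell$-groups.
Theorem~\ref{Thm:Main} supplies continuity; it implies these results and
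disproves Kantor's conjecture. It needs no dilation and no unimodular
triangulation.

Like the proof in \cite{LTT}, ours consists of a stable classification,
based on the induction of Betke and Kneser \cite{BK}, followed by a
cancellation argument going back to Zylev \cite{Zyl}. For homeomorphisms,
however, one can neither stabilise by disjoint unions nor exchange pieces
freely. We stabilise by cutting along a hypersurface and inserting a
{\it lens}, the region under the graph of a PL function with integer
coefficients. Section~\ref{Sec:Lenses} shows that the result does not
depend on where the lens is inserted. Section~\ref{Sec:Stable} proves
Theorem~\ref{Thm:Main} up to insertion of lenses.
Section~\ref{Sec:Cancel} proves that lenses can be cancelled, for manifolds
of arbitrary topological type. Rational points of small denominator are the
main obstacle there, and to deal with them we use the congruence subgroup
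theorem for $\SL_n(\Z)$.

Through Mundici's equivalence \cite{Mu86} all these results apply to
MV-algebras. The algebraic statements are collected in
Section~\ref{Sec:Final}.

\section{Simplicial geometry}

We use \cite{RS} for PL topology, \cite{Ewa} for fans and \cite{Mu11} for
rational polyhedra. The join is written $*$.

\subsection{Subdivisions, collapses and shellings}

We shall need the following known results.

\begin{theorem}\label{Thm:Known}
\leavevmode
\begin{itemize}
\item[(i)] {\rm\cite[Theorem~1]{Whi35}, \cite[Theorem~4]{Whi39}}
Given two triangulations of a polyhedron, some stellar subdivision of the
first subdivides the second. If a complex collapses to a subcomplex, this
remains true after a stellar subdivision.
\item[(ii)] {\rm\cite{Bey1}} A subdivision of a rational triangulation can
be made rational, without changing its combinatorial type, by moving each
vertex slightly within its carrier. Hence PL homeomorphic pairs of rational
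polyhedra have isomorphic rational triangulations.
\item[(iii)] {\rm\cite{AB}} A triangulated PL ball or sphere becomes
shellable after finitely many derived, hence stellar, subdivisions.
\item[(iv)] {\rm\cite{Hat}} Two, not necessarily simplicial, triangulations
of a compact connected surface with the same vertices are related by
isotopy and diagonal flips.
\item[(v)] {\rm\cite{Cas}} Two triangulations of a PL ball that agree on
the boundary are related by bistellar moves.
\item[(vi)] {\rm\cite{Wh}} An {\em empty} lattice tetrahedron, one whose
only lattice points are its vertices, is unimodularly equivalent to the
convex hull of two primitive segments lying in $\R^2\times\{0\}$ and
$\R^2\times\{1\}$.
\end{itemize}
\end{theorem}

\subsection{$\Z$-maps}

A {\it $\Z$-map} is a continuous map that is locally given by finitely many
affine pieces with integer coefficients. A {\it $q$-point} is a rational
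point $v$ whose coordinates have least common denominator $\den(v)=q$.
A point is {\it irrational} if at least one of its coordinates is.
Denominators are preserved by $\Z$-homeomorphisms.

Every rational triangulation has regular subdivisions of arbitrarily small
mesh. The {\it hat} at a vertex $v$ of a regular triangulation is the
function that is affine on each simplex, equals $1/\den(v)$ at $v$ and
vanishes at the other vertices. A function affine on each simplex is a
$\Z$-map exactly when it is an integer combination of hats
\cite[Lemma~3.7]{Mu11}. In particular, at a $q$-point $b$ there are
{\it spikes} with arbitrarily small support, by which we mean $\Z$-maps
$0\leq f\leq1/q$ with $f(b)=1/q$.

\begin{lemma}\label{Lem:Zmaps}
Let $K$ be a compact subset of a rational polyhedron $X$, and let $f\geq0$
be a $\Z$-map on $X$.
\begin{itemize}
\item[(i)] Every neighbourhood of $K$ supports a $\Z$-map $X\to[0,1]$ that
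equals $1$ near $K$.
\item[(ii)] If open sets $V_1,\ldots,V_r$ cover $\supp f$, then
$f=\sum f_i$ with $\Z$-maps $f_i\geq0$ supported in $V_i$. We may require
$f_1=f$ near a given point of $V_1$.
\item[(iii)] If $K$ has no point of denominator $\leq q$, then every
continuous function on $K$ is within $1/q$ of a $\Z$-map, and some $\Z$-map
takes $K$ into $(0,1/q]$.
\item[(iv)] If $f$ vanishes at all points of denominator $\leq q$, it is a
sum of $\Z$-maps with values in $[0,1/q]$ and arbitrarily small supports.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), (iii) and (iv) use the hats of a sufficiently fine regular
triangulation. For (ii) take suitable cutoffs $u_i$ from (i) and a large
integer $m$, and put $f_i=\min(f-f_1-\cdots-f_{i-1},\,mu_i)$.
\end{proof}

For $k\geq2$ the group $\SL_k(\Z)\ltimes\Z^k$ is transitive on the
$q$-points of $\R^k$. Let $\Gamma(q)$ be the kernel of
$\SL_k(\Z)\to\SL_k(\Z/q)$.

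\begin{lemma}\label{Lem:Directions}
If $k\geq2$ and $0\neq e\in\Z^k$, the directions of the vectors in
$\Gamma(q)e$ are dense in the sphere.
\end{lemma}

\begin{proof}
Given $w\in\Z^k$ not parallel to $e$, choose an integer linear form with
$\ell(w)=0<\ell(e)$, and apply $x\mapsto x+mq\ell(x)w$ with $m\to\infty$.
\end{proof}

\subsection{Lattice complexes and $\Z$-manifolds}

Let $H^n=\{x\in\R^n\mid x_1\geq0\}$. A {\it $\Z$-manifold} is a manifold,
possibly with boundary, with an atlas whose transition maps are
$\Z$-homeomorphisms between open subsets of $H^n$. Its {\it strata} are its
interior and its boundary. Denominators, and Lebesgue measure on each
stratum, do not depend on the chart. For compact $M$ we let $\ehr_M(m)$ be
the number of points whose denominator divides $m$.

A {\it lattice complex} is a finite simplicial complex whose simplexes are
identified with lattice simplexes, compatibly along faces. Its $\Z$-maps
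are defined simplex by simplex. It is $\Z$-homeomorphic to a rational
polyhedron, namely its image under the hats of a regular subdivision.
A {\it lattice ball} is a lattice complex that is a PL ball. Products of
lattice balls with lattice intervals, triangulated without new vertices,
are lattice balls.

Suppose the lattice complex $A$ is a PL $n$-manifold. A {\it wall} of $A$
is a subcomplex $D\subseteq\partial A$ that is a PL $(n-1)$-manifold. For a
$\Z$-map $f\geq0$ on $D$ we put
\[
A^f=A\cup\{(x,t)\mid x\in D,\ 0\leq t\leq f(x)\},
\]
where $(x,0)$ is identified with $x$.

\begin{lemma}\label{Lem:Collar}
Such an $A$ is a $\Z$-manifold. Every wall $D$ has a {\em collar}, that is,
an open neighbourhood $\Z$-homeomorphic to $D\times(-\varepsilon,0]$ by a
map that is the identity on $D$.
\end{lemma}

\begin{proof}
We first recall an argument of Beynon \cite{Bey2}: two pairs of rational
fans with PL homeomorphic links have $\Z$-homeomorphic supports. By
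Theorem~\ref{Thm:Known}(ii) they have isomorphic rational simplicial
subdivisions. Make the first regular by stellar subdivisions, copying these
combinatorially in the second. Then make the second regular, copying each
step in the first at the sum of the primitive generators of the
corresponding cone; this preserves regularity. Matching primitive
generators gives the $\Z$-homeomorphism.

Apply this to the cones of $(A,D)$ at a vertex. The open stars of the
vertices cover $A$, so $A$ is a $\Z$-manifold and $D$ has local collars.

We patch these by Connelly's method \cite{Con}. Write $1=\sum f_i$ on $D$,
with each $f_i\geq0$ supported in the base of a local collar. The shear
$(x,t)\mapsto(x,t+f_1(x))$ of the first local collar, extended by the
identity, identifies a neighbourhood of $D$ in $A$ with a neighbourhood of
the graph of $f_1$ in $A^{f_1}$. So that graph has local collars too, and
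we can continue with $f_2,f_3,\ldots$. In the end a neighbourhood of $D$ is
identified with a neighbourhood of $D\times\{1\}$ in $A^1$, which contains
a collar.
\end{proof}

\section{$\Z$-manifolds and lenses}\label{Sec:Lenses}

In Sections~\ref{Sec:Lenses}--\ref{Sec:Cancel} we fix $n\geq3$ and write
$H=H^n$. Unless otherwise stated, $\Z$-manifolds are $n$-dimensional and
oriented. An {\it embedding} is an orientation-preserving
$\Z$-homeomorphism onto an open subset, and an {\it isomorphism} ($\cong$)
is a surjective embedding. An embedding {\it near} a set is one defined on
a neighbourhood of it. A $\Z$-manifold is {\it admissible} if both its
strata are connected.

{\it If $n=3$, all germs, lenses and boxes are taken in the interior.}
Thus the stratum $S$ in which we work always has dimension $k\geq3$. Its
{\it free coordinates} are $x_2,\ldots,x_n$ if $S=\partial H$, and all the
coordinates otherwise. A {\it box} for $S$ is a product of bounded
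intervals that is open in $H$ and meets $S$; we take it inside $S$ if $S$
is the interior. Distances are measured in the maximum norm.

\subsection{Homogeneity}

Nontrivial shears never have compact support, but their commutators may.

\begin{lemma}\label{Lem:Commutator}
Let $y\in S$, and let $x_i,x_l$ be distinct free coordinates with $y_l$
irrational. Let $\eta>0$, with $5\eta<y_1$ if $y$ is interior. If $\ell$ is
an integer affine function independent of $x_i$ and $|\ell(y)|<\eta$, then
$x\mapsto x+\ell(x)e_i$ agrees near $y$ with an automorphism of $H$
supported within distance $5\eta$ of $y$.
\end{lemma}

\begin{proof}
Let $x_j$ be a third free coordinate. Since $\Z+\Z y_l$ is dense, there is
a $\Z$-map $G$, independent of $x_j$, with $G(y)\neq0$ and $|G|\leq\eta$,
supported in the tube $T_j$ of radius $\eta$ around $y+\R e_j$. Choose a
$\Z$-map $F$, independent of $x_i$, with $F=\ell$ near $y$ and
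$|F|\leq\eta$, supported in the tube $T_i$ of radius $|G(y)|/2$ around
$y+\R e_i$. Put
\[
a(x)=x+F(x)e_i,\qquad b(x)=x+G(x)e_j,\qquad c=ab^{-1}a^{-1}b.
\]
As $b(y)\notin T_i$, we have $c=a$ near $y$. If $\|x-y\|>5\eta$, the closed
$4\eta$-ball around $x$ misses one of the tubes, so $c(x)=x$.
\end{proof}

\begin{theorem}\label{Thm:Homogeneous}
Let $M$ be admissible, let $y\in H$ be irrational, and let $\alpha,\beta$
be embeddings near $y$ into $M$. Then $\psi\alpha=\beta$ near $y$ for some
compactly supported automorphism $\psi$ of $M$.
\end{theorem}

\begin{proof}
Let $S$ be the stratum of $y$ and $B$ a box containing $y$. Call a germ
{\it realisable} if it is the germ of a compactly supported automorphism
of $B$.

\smallskip\noindent{\it Step} (A):
Suppose $y_l$ is irrational. Let $\mathcal T_l$ be the group generated by
the maps $x_i\mapsto x_i+mx_l+c$, where $i\neq l$ is free and $m,c\in\Z$.
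If $\tau\in\mathcal T_l$ and $\tau(y)\in B$, then $\tau$ is realisable at
$y$. Indeed, by density of $\Z+\Z y_l$ it is a product of such maps that
move $y$ in arbitrarily small steps along a fixed path in $B$, and
Lemma~\ref{Lem:Commutator} applies to each step. After making a second free
coordinate irrational we can move $x_l$ as well. Hence realisable affine
germs take $y$ to a dense subset of $B\cap S$.

\smallskip\noindent{\it Step} (B):
Call $y$ {\it generic} if $1$ and its free coordinates are linearly
independent over $\mathbb Q$. Two integer affine functions that agree at
such a point agree on $S$. So every embedding $g$ near a generic $y$ into
$H$ is affine near $y$. We claim that $g$ is realisable if $g(y)\in B$.

First suppose that $g$ preserves a free coordinate $x_l$. Then $g$ is a
product of elements of $\mathcal T_l$ and of maps $x_i\mapsto x_i\pm x_j$,
with $i\neq l$ free and $j\neq i$. The latter normalise $\mathcal T_l$.
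So we may write $g=\tau g_r\cdots g_1$, where $\tau\in\mathcal T_l$ and
each $g_h$ has the form $x_i\mapsto x_i\pm x_j+mx_l+c$ and moves
$g_{h-1}\cdots g_1(y)$ as little as we please. Lemma~\ref{Lem:Commutator}
and Step~(A) show that $g$ is realisable.

In general fix distinct free coordinates $x_l,x_j$, and put $z_1=x_l$ and
$z_2=x_l\circ g$. Their linear parts on $S$ are primitive. As $k\geq3$,
there is an integer affine function $w$ such that, for $h=1,2$, the linear
parts of $z_h,w$ on $S$ extend to a lattice basis. Adding $mx_l+c$ to $w$,
we put $w(y)$ in the $j$th side of $B$. Complete the two bases, choose the
sign of a third member to fix the orientation, and adjust the values of the
new members at $y$ in the same way. We obtain affine embeddings $g_1,g_2$
near $y$ with
\[
g_h(y)\in B,\qquad (x_l,x_j)\circ g_h=(z_h,w).
\]
Each of $g_1$, $g_2g_1^{-1}$ and $gg_2^{-1}$ preserves a free coordinate.
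This proves the claim.

Thus any two embeddings near $y$ that take $y$ into the same box of $M$
differ by a compactly supported automorphism. By Step~(A) the possible
images of $y$ are dense in the corresponding stratum of $M$, which is
connected. The theorem follows for generic $y$.

\smallskip\noindent{\it Step} (C):
Let $y$ be any irrational point, and take $B$ in the domains of $\alpha$
and $\beta$. Step~(B), at a generic point of $B\cap S$, gives $\psi_0$ with
$\psi_0\alpha=\beta$ on an open set $O\subseteq B$ meeting $S$. Step~(A)
gives a compactly supported automorphism $\rho$ of $B$ with $\rho(y)\in O$.
Take $\psi=(\beta\rho^{-1}\beta^{-1})\psi_0(\alpha\rho\alpha^{-1})$.
\end{proof}

We note for later use a consequence of Step~(A). A sufficiently small
neighbourhood of an irrational point embeds in any given open subset of a
$\Z$-manifold that meets the corresponding stratum.

\subsection{Inserting and moving lenses}

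We write the points of $H=H^{n-1}\times\R$ as $(x,t)$.

\begin{definition}
A {\it lens} is a pair $(f,s)$, where $f\geq0$ is a compactly supported
$\Z$-map on $H^{n-1}$ and $s$ is an irrational number. It is {\it interior}
if $\supp f$ misses $\partial H^{n-1}$. Its {\it cut} and its {\it body} are
\[
C(f)=\supp f\times\{s\},\qquad
\Lambda(f)=\{(x,t)\mid x\in\supp f,\ s\leq t\leq s+f(x)\}.
\]
A {\it placement} of the lens in $M$ is an embedding near $C(f)$ into $M$.
\end{definition}

Let $\alpha$ be a placement, defined on $V\times(s_0,s_1)$. We form
$M+_\alpha f$ by gluing $M\setminus\alpha(C(f))$ to
\[
V_f=\{(x,t)\mid x\in V,\ s_0<t<s_1+f(x)\}.
\]
Here $\alpha(x,t)$ is identified with $(x,t)$ for $t\leq s$, and with
$(x,t+f(x))$ for $t\geq s$. The result is a $\Z$-manifold, homeomorphic to
$M$ by stretching vertical lines. It retains all rational points of $M$,
and its counting function exceeds that of $M$ by an amount depending only
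on $f$. Conversely, an embedding $\alpha$ near $\Lambda(f)$ into $W$
exhibits $W$ as the result of inserting the lens in a $\Z$-manifold, which
we denote by $W-_\alpha f$.

The set $V_f$ does not involve $s$. So the cut may be {\it slid} vertically
within the chart, or replaced by the graph of a continuous function,
without changing the result. For the same reason, inserting $f$ and $g$ in
one chart amounts to inserting $f+g$. In particular
\[
(M+_\alpha f)-_\alpha g=M+_\alpha(f-g)\qquad(0\leq g\leq f).
\]
By Lemma~\ref{Lem:Zmaps}(ii), insertion along a graph amounts to the
insertion of finitely many lenses whose cuts are as near the graph as we
please. Sliding is related to mutations of polytopes \cite{ACGK} and to
nodal slides \cite{Sym}.

\begin{theorem}\label{Thm:Transport}
Let $M$ be admissible and let $(f,s)$ be a lens.
\begin{itemize}
\item[(i)] Let $O\subseteq M$ be nonempty and open, and suppose it meets
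$\partial M$ unless the lens is interior. Then $f=\sum f_i$ for lenses
$(f_i,s)$ having placements in $O$ with disjoint cuts.
\item[(ii)] The manifold obtained by inserting these lenses is independent
of all choices, up to an isomorphism that is the identity outside a compact
set.
\item[(iii)] Let $\alpha,\beta$ be placements of $(f,s)$, and let $p=(b,t)$
with $s<t<s+f(b)$. The isomorphism $M+_\alpha f\to M+_\beta f$ can be
chosen to be the identity near $p$ in the coordinates of $V_f$.
\end{itemize}
\end{theorem}

\begin{proof}
(i) Embed in $O$ a box $V\times J$ with $s\in J$, meeting the boundary if
the lens is not interior. The maps $(x,t)\mapsto(x+tm+c,t)$, with
$m,c\in\Z^{n-1}$, induce a dense group of translations of the level $t=s$.
So $\supp f$ is covered by the interiors of finitely many compact sets,
say $r$ of them, each of which can be translated into $V$. For sets meeting
the boundary we use translations parallel to it.

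Choose $q$ with $s+2r/q\in J$, and let $Z$ be the finite set of points of
$\overline V$ of denominator $\leq q$. A further small translation parallel
to the boundary moves $Z$ off itself. Hence, splitting each set in two, we
get $2r$ compact sets whose translates lie in $V\setminus Z$. Take a
$\Z$-map $G$ with values in $(0,1/q]$ on these translates, and follow the
$i$th translation by $(x,t)\mapsto(x,t+iG(x))$. The images are now
disjoint, and Lemma~\ref{Lem:Zmaps}(ii) gives the $f_i$. We may have
$f_1=f$ near any given point.

(ii) and (iii). First let $\alpha,\beta$ be placements of $(f,s)$ with
disjoint cuts, and shrink their domains so that their images are disjoint.
The complement $M^\circ$ of the two cuts is admissible, because a path can
be led around a cut inside its chart. Take an irrational $s'<s$ close to
$s$. For each $x\in\supp f$, Theorem~\ref{Thm:Homogeneous} gives a
compactly supported automorphism of $M^\circ$ carrying $\alpha$ to $\beta$
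near $(x,s')$. Therefore $f=\sum f_i$, where one such automorphism $\psi_i$
works near all of $\supp f_i\times\{s'\}$.

Now transfer the summands in turn. Slide $f_i$ from height $s$ to height
$s'$ in $\alpha$, apply $\psi_i$, and slide it back to height $s$ in
$\beta$. The map $\psi_i$ does not disturb what is stored at height $s$.
This gives $M+_\alpha f\cong M+_\beta f$. If $f_1=f$ near $b$ and
$t<s'+f(b)$, only the first transfer involves $p$, and it preserves the
coordinates near $p$.

Finally consider any two systems of placements. Take a common refinement of
the two decompositions of $f$, using the Riesz decomposition property of
$\ell$-groups. By (i), a further refinement has disjoint placements in an
open set missing all the given cuts. The case already proved moves either
system there, one summand at a time. For (iii), let the first summand equal
$f$ near $b$, and move the others in the complement of $p$.
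\end{proof}

We may therefore write $M+\lambda$ for any formal sum $\lambda$ of lenses.
Then $(M+\lambda)+\mu\cong M+(\lambda+\mu)$, and $(f+g,s)$ has the same
effect as $(f,s)+(g,s)$. We write $M\approx M'$ if
$M+\lambda\cong M'+\lambda$ for some $\lambda$.

\begin{corollary}\label{Cor:Swap}
Let $\alpha,\beta$ be embeddings near $\Lambda(f)$ into an admissible $W$,
with disjoint images. Then $W-_\alpha f\cong W-_\beta f$, by a map that is
the identity outside a compact set. For $p$ as in
Theorem~{\rm\ref{Thm:Transport}(iii)}, some automorphism of $W$ carries
$\alpha$ to $\beta$ near $p$.
\end{corollary}

\begin{proof}
Both manifolds result from inserting $f$ in $(W-_\alpha f)-_\beta f$.
Once they are identified, $W$ results from two placements of $f$ in one
manifold, and Theorem~\ref{Thm:Transport}(iii) applies.
\end{proof}

\subsection{Compression}

The classical disc theorem is proved by shrinking a disc into a small open
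set. Here volume prevents this, but lenses can supply the room.

\begin{definition}
Let $K$ be compact and $O$ open in a $\Z$-manifold $U$. We say that $K$
{\it compresses into} $O$ if there are
\begin{itemize}
\item[(a)] $U'$, obtained from $U$ by successive insertions of lenses away
from $K$;
\item[(b)] $U''$, obtained from $U$ by successive insertions inside $O$,
which turn $O$ into $O''$;
\item[(c)] an isomorphism $U'\to U''$, equal to the identity outside a
compact set, that takes $K$ into $O''$.
\end{itemize}
\end{definition}

This property passes to compact subsets and to small compact neighbourhoods
of $K$. It has two immediate consequences.
\begin{itemize}
\item[(C1)] If $O$ embeds in $W$, there is an embedding near $K$ into a
manifold obtained from $W$ by inserting lenses in the image of $O$.
\item[(C2)] Let the embeddings $\alpha,\beta\colon U\to W$ agree on $O$.
Insert the lenses of (a) in $W$, once through $\alpha$ and once through
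$\beta$. The results are related by an isomorphism carrying $\alpha$ to
$\beta$ near $K$.
\end{itemize}
For (C2), note that (c) identifies both results with the manifold obtained
by inserting the lenses of (b) in $\alpha(O)=\beta(O)$.

\begin{lemma}\label{Lem:Push}
\leavevmode
\begin{itemize}
\item[(i)] If $K$ compresses into every neighbourhood of $K_1$, and $K_1$
compresses into $O$, then $K$ compresses into $O$.
\item[(ii)] Let a chart of $U$ contain the slab
$\{(x,t)\mid x\in\supp f,\ s_0(x)\leq t\leq s_1(x)\}$, where $f\geq0$ is a
compactly supported $\Z$-map and $s_0<s_1$ are continuous. Put
\[
r(x,t)=\bigl(x,\max(s_0(x),t-f(x))\bigr)
\]
on the slab, and let $r$ be the identity elsewhere. If $K$ misses the top
of the slab, and $O$ contains its bottom and $r(K)$, then $K$ compresses
into $O$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $h_1$ compress $K_1$ into $O$. Choose a neighbourhood $O_1$ of
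$K_1$ that avoids the lenses in the source of $h_1$ and is mapped into
$O''$. Let $h_2$ compress $K$ into $O_1$. Insert the source lenses of $h_1$
in the target of $h_2$, and pull them back by $h_2$; they stay away from
$K$. Insert the target lenses of $h_2$ in the source of $h_1$, and push
them forward by $h_1$; they land in $O''$. The two enlarged isomorphisms
can now be composed.

(ii) Insert $f$ along the top to get $U'$, and along the bottom to get
$U''$. Sliding identifies the two. It sends $z\in K$ either to $r(z)$ or
into the material inserted at the bottom.
\end{proof}

\begin{lemma}\label{Lem:Ball}
Let $n\geq4$, and let $K\subseteq U$ be a $\Z$-homeomorphic copy of a
lattice ball. Suppose that $K\cap\partial U$ is a subcomplex and a PL
$(n-1)$-ball, and that either $K\subseteq\partial U$ or $\dim K=n$. Then
$K$ compresses into every neighbourhood of some irrational point
$y\in\partial U$.
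\end{lemma}

\begin{proof}
The pair $(K,K\cap\partial U)$ is PL homeomorphic to a simplex paired with
itself or with a facet. By Theorem~\ref{Thm:Known}(i),(ii), $K$ has a
rational triangulation, each simplex of which is linear in some chart, that
collapses first to $K\cap\partial U$ and then to a vertex. A vertex
compresses into every neighbourhood of a nearby irrational point below it,
by Lemma~\ref{Lem:Push}(ii). So it suffices to treat one elementary
collapse $K_1\cup\sigma\searrow K_1$, where $\sigma=v*F$ and $F$ is the
free face. Let $O$ be a neighbourhood of $K_1$.

Either $\sigma\subseteq\partial U$, or $\sigma\setminus K_1$ is interior.
In both cases there are coordinates near $\sigma\setminus K_1$ in which the
direction from $v$ to the barycentre of $F$ is vertical. Then $\sigma$ is
the region between the graphs of functions $a\leq c$, and the graph of $a$
is $\sigma\cap K_1$. The projection $E$ of $\sigma\setminus O$ is compact,
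and $a<c$ on $E$. Extend $a,c$ continuously and put $s_0=a+\eta$,
$s_1=c+\eta$. For small $\eta>0$, the slab over a small neighbourhood $V$
of $E$ misses $K_1$, its top misses $\sigma$, and $O$ contains its bottom
and the part of $\sigma$ below it. Apply Lemma~\ref{Lem:Push}(ii) with $f$
supported in $V$ and $f\geq s_1-s_0$ on $E$.
\end{proof}

A lens $(f,s)$ is {\it $q$-high} if $f$ vanishes at all points of
denominator $\leq q$. A sum of lenses is $q$-high if its terms are.

\begin{lemma}\label{Lem:Convex}
Let $U\subseteq H$ be open, and let $K\subseteq U$ be a compact convex
neighbourhood of $p$, lying in the interior of $H$ if $p$ does. Suppose
$K\setminus\{p\}$ has no point of denominator $\leq q$. Then $K$ compresses
into every neighbourhood $O$ of $p$, using only $q$-high lenses and
changing nothing near $p$.
\end{lemma}

\begin{proof}
The two restrictions are preserved in Lemma~\ref{Lem:Push}(i), and we
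impose them throughout. Let $B_0\subseteq K\cap O$ be a closed Euclidean
ball of $H$ around $p$. Suppose that $K$ does not compress into $O$.
Compressibility passes to small neighbourhoods, so Zorn's lemma gives a
minimal compact convex set $C$, with $B_0\subseteq C\subseteq K$, that does
not compress. A point $y\in C$ at greatest Euclidean distance from $p$ is
an exposed point of $C$ outside $B_0$.

There is a primitive vector $e$, parallel to the stratum of $y$ and with
direction arbitrarily near that of $y-p$, such that $y+\R e$ has no point
of denominator $\leq q$. If $y$ is irrational this holds because $y$ lies
on at most one rational line. If $\den(y)=d>q$, choose coordinates in which
one free coordinate of $y$ is $1/d$, and let $e_j$ be another free
direction. All denominators on $y+\R e_j$ are divisible by $d$. The same
then holds on $y+\R e$ for every $e\in\Gamma(d)e_j$, and
Lemma~\ref{Lem:Directions} applies.

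Take coordinates with $e=e_n$, and write $y=(b,t)$. For small $\eta>0$ the
point $y-\eta e$ is interior to $C$ relative to $H$, while
$y+\eta e\notin C$. Choose a neighbourhood $V$ of $b$, without points of
denominator $\leq q$, such that $V\times[t-\eta,t+\eta]$ lies in
$U\setminus B_0$, has its bottom in $C$ and has its top outside $C$. Let
$f\geq0$ be supported in $V$, with $f\geq2\eta$ near $b$. Cut off from $C$,
by a hyperplane, a sufficiently small cap around $y$. The remaining convex
set $C_1\supseteq B_0$ contains the bottom and $r(C)$. By
Lemma~\ref{Lem:Push}(ii), $C$ compresses into every neighbourhood of $C_1$.
But $C_1$ compresses into $O$ by minimality, a contradiction.
\end{proof}

\section{Stable classification of lattice balls}\label{Sec:Stable}

\begin{lemma}\label{Lem:Attach}
Let $D$ be a wall of a lattice $n$-ball $B$, with $D=\partial B$ if $n=3$,
and let $f\geq0$ be a $\Z$-map on $D$. Then $B^f$ is isomorphic to a
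manifold obtained by inserting lenses in $B\setminus D$. The isomorphism
sends $(x,f(x))$ to $x$ for $x\in D$.
\end{lemma}

\begin{proof}
Insert $f$ along $D\times\{s\}$ in a collar, where $s<0$ is irrational.
The result is $B^f$. By Lemma~\ref{Lem:Zmaps}(ii), $f$ is a sum of
functions supported in charts of $D$.
\end{proof}

Let $T_j=\conv(0,e_1,\ldots,e_j)$ be the unimodular $j$-simplex.

\begin{theorem}\label{Thm:Stable}
If $P$ and $Q$ are lattice $n$-balls with $\ehr_P=\ehr_Q$, then
$P\approx Q$ for suitable orientations.
\end{theorem}

\begin{proof}
The case $n=3$, in which only interior lenses are allowed, is treated
separately.

\medskip\noindent{\bf Part 1:} $n\geq4$.

\smallskip\noindent{\it Step} (A):
Let $\mathscr S$ be the set of formal differences $M-\lambda$, where $M$ is
compact and admissible with nonempty boundary, and $M-\lambda=M'-\lambda'$
means $M+\lambda'\approx M'+\lambda$.

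Let $B$ be an oriented lattice $n$-ball and $D$ a wall that is a ball.
Orient $D\times[0,\varepsilon)$ as a part of $B^1$. An embedding $\alpha$
of $D\times[0,\varepsilon)$ in $M$ allows us to glue $B$ to $M$ along $D$,
giving a $\Z$-manifold $M\cup_\alpha B$ homeomorphic to $M$. By
Lemma~\ref{Lem:Ball} with $K=D$, and (C1), such an $\alpha$ exists after
inserting lenses in any prescribed open set meeting $\partial M$. Given two
such embeddings, Theorem~\ref{Thm:Homogeneous} lets us assume that they
agree near the point $y$ of Lemma~\ref{Lem:Ball}. Then (C2) gives
$M\cup_\alpha B\approx M\cup_\beta B$. Hence
\[
\Theta_{B,D}(M-\lambda)=\bigl((M+\mu)\cup_\alpha B\bigr)-(\lambda+\mu)
\]
is a well-defined map of $\mathscr S$ to itself. These maps commute, since
the gluings can be made in disjoint open sets.

They are also injective. Suppose $M\cup_\alpha B\approx M'\cup_\beta B$.
After inserting lenses away from $B$, we have two embeddings of
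$B\cup(D\times[0,\varepsilon))$ in one manifold. The same argument, with
$K=B$, matches them near $B$ after further insertions away from $B$.
Removing $B\setminus D$ gives $M\approx M'$.

Invert all these maps formally. This embeds $\mathscr S$ in a set on which
they generate an abelian group of permutations. The function $\ehr$ extends
to this set, since each lens and each $\Theta_{B,D}$ changes it by a fixed
amount.

\smallskip\noindent{\it Step} (B):
If the wall $D$ of $A$ is a ball, then $A\cup_D(D\times[0,1])$ lies in the
orbit of $A$ and in that of $D\times[0,1]$. Repeating this with simplexes
of decreasing dimension, we see that every lattice $n$-ball $A$ lies in the
orbit of $[0,1]^n$. This orbit is a torsor under an abelian group $G$.
Write $[A]$ for the class of $A$. Integer combinations of classes with
coefficient sum $1$ make sense, and $\ehr$ respects them.

The difference $[A\cup_DB]-[A]\in G$ depends only on $(B,D)$. Using this
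twice gives
\begin{align*}
[A\cup_DB]-[A]&=[(D\times[0,1])\cup_DB]-[D\times[0,1]],\\
[(D\times[0,1])\cup_DB]-[B]&=[D\times[0,2]]-[D\times[0,1]].
\end{align*}
Put $\delta(A)=[A]$ if $\dim A=n$, and define recursively
\[
\delta(A)=2\delta(A\times[0,1])-\delta(A\times[0,2])
\]
for lattice balls of smaller dimension. These need no orientation, since a
product with an interval has a reflection. Since $2(m+1)-(2m+1)=1$, the
counting function of $\delta(A)$ is $\ehr_A$. For lattice $j$-balls glued
along a $(j-1)$-ball in their boundaries we have
\begin{equation}\label{Eq:Glue}
\delta(A\cup_DB)=\delta(A)+\delta(B)-\delta(D).
\end{equation}
For $j=n$ this follows from the two identities above. For smaller $j$ it
follows by descending induction, on multiplying by $[0,1]$ and $[0,2]$.

Let $G_0\subseteq G$ be generated by $\delta(T_j)-\delta(T_0)$,
$1\leq j\leq n$, and let $\bar\delta(A)$ be the image of
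$\delta(A)-\delta(T_0)$ in $G/G_0$. We shall show that $\bar\delta=0$.

\smallskip\noindent{\it Step} (C):
We first treat shellable balls, by the induction of \cite{BK}. Assume the
assertion for shellable balls of dimension less than $j$. In a shelling of
a $j$-ball, each simplex is attached along a nonempty proper union of its
facets, which is a shellable ball. By \eqref{Eq:Glue}, the value of
$\bar\delta$ is the sum of its values on the $j$-simplexes.

Let $\tau$ be a lattice $j$-simplex that is not unimodular. Some lattice
point in its affine hull has non-integer barycentric coordinates. Their
fractional parts have a positive integer sum $m$, less than the number of
nonzero parts. Subtract $1$ from $m-1$ of the nonzero parts. We get a
lattice point $p$ with barycentric coordinates $|a_i|<1$. Let $F_i$ be the
facets of $\tau$. Then $\conv(\tau\cup\{p\})$ has the two triangulations
\[
\{\tau\}\cup\{p*F_i\mid a_i<0\}\qquad\text{and}\qquad\{p*F_i\mid a_i>0\}.
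\]
Both are shellable, being isomorphic to unions of facets of a
$(j+1)$-simplex. The volume of $p*F_i$ is $|a_i|$ times that of $\tau$.
Induction on the volume gives $\bar\delta(\tau)=0$.

\smallskip\noindent{\it Step} (D):
Write an arbitrary lattice ball of dimension $\leq n$, as a simplicial
complex, in the form $A=\Delta*L$. Here $\Delta$ is a possibly empty
simplex and $L$ is a PL ball or sphere, possibly empty. We use induction on
$\dim L$. If $\dim L\leq0$, then $A$ is shellable. Otherwise, by
Theorem~\ref{Thm:Known}(iii) and Step~(C), it suffices to realise each
combinatorial stellar subdivision $L'$ of $L$ by a lattice ball
$A'=\Delta*L'$ with $\bar\delta(A')=\bar\delta(A)$.

Let $\sigma=c*\sigma'$ be the simplex to be subdivided, with $c$ a vertex.
Put
\[
B=\Delta*\sigma*\lk_L\sigma,\qquad
D=\Delta*\partial\sigma*\lk_L\sigma,\qquad
L_1=\partial\sigma'*\lk_L\sigma .
\]
Then $D$ is a wall of $B$, and $B\setminus D$ is open in $A$. Let $f$ be a
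positive multiple of the barycentric coordinate of $c$ that is a $\Z$-map
on $D$. Then $B^f$ is obtained by gluing a lattice ball $\Delta*c*c'*L_1$
to $B$ along $\Delta*c*L_1$. As $\dim L_1<\dim L$, the induction hypothesis
and \eqref{Eq:Glue} give $\bar\delta(B^f)=\bar\delta(B)$.

Replace $B$ by $B^f$ in $A$, attaching the rest of $A$ to the graph of $f$.
The result $A'$ has the required combinatorial type, with $c$ as the
subdividing vertex. By Lemma~\ref{Lem:Attach}, $A'$ and $B^f$ arise from
$A$ and $B$ by inserting the same lenses. (If $\dim A<n$, first multiply by
the intervals occurring in the definition of $\delta$.) Hence
$\delta(A')-\delta(A)=\delta(B^f)-\delta(B)$, as needed.

\smallskip
We have shown that $[P]=\sum_ja_j\delta(T_j)$ for integers $a_j$ of sum
$1$. Then $\ehr_P=\sum_ja_j\ehr_{T_j}$. The polynomials $\ehr_{T_j}$ have
distinct degrees, so $\ehr_P$ determines the $a_j$. Thus $[P]=[Q]$, that
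is, $P\approx Q$.

\medskip\noindent{\bf Part 2:} $n=3$.

Subdivide $P$ and $Q$ into empty tetrahedra. All their triangles are then
unimodular.

Start with the plane fan generated by $e_1,e_2,-e_1-e_2$, and repeatedly
insert the sum of two adjacent generators. This gives a regular fan with
$j$ rays for each $j\geq3$. Let $h_j$ be the hat at the origin of the
polygon bounded by the cycle of generators. Up to $\SL_2(\Z)$ we have
\[
h_{j+1}-h_j=\omega,\qquad\text{where }\
\omega(x,y)=\max\bigl(0,\min(x,y,1-x,1-y)\bigr).
\]
After integer translations these functions define interior lenses, and
$(h_j,s)$ has the same effect as $(h_3,s)+(j-3)(\omega,s)$.

For lattice $3$-balls with the same unimodular boundary triangulation,
write $A\equiv B$ if they become isomorphic relative to the boundary after
inserting lenses $(h_j,s)$, not necessarily the same ones, in each. Only
finitely many collars will occur, so one small irrational $s<0$ serves
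throughout. By Theorem~\ref{Thm:Transport} this is an equivalence relation,
and it is compatible with substitution in a larger ball.

If $h$ is the hat at a vertex of $\partial B$ of degree $j$, then
$B^h\equiv B$. Indeed, the closed star of the vertex is $\Z$-homeomorphic
to the support of $h_j$. This identification extends to neighbourhoods, by
Lemma~\ref{Lem:Collar} applied outside the two boundary circles. So the
lens inserted in Lemma~\ref{Lem:Attach} is $(h_j,s)$.

Give the two sides $\sigma*\partial\sigma'$ and $\partial\sigma*\sigma'$ of
a bistellar move unimodular tetrahedra. If $\sigma$ is a vertex, the first
is the cone over their common boundary. Otherwise it becomes that cone on
attaching the hat at a vertex of $\sigma$. The same holds for the second,
so
\begin{equation}\label{Eq:Bistellar}
\sigma*\partial\sigma'\equiv\partial\sigma*\sigma'.
\end{equation}

Next, $T\equiv T_3$ for every empty tetrahedron $T$. We use induction on
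its normalised volume $q$, and assume $q>1$. By
Theorem~\ref{Thm:Known}(vi) its vertices may be taken to be
\[
a=(0,0),\quad b=(v,0),\quad c=(0,1),\quad d=(w,1),
\]
with $v,w\in\Z^2$ primitive and $\det(v,w)=q$. Complete $v$ to a basis
$v,v_1$ with $0<\det(v_1,w)<q$, and put $p=(v_1,0)$. After interchanging
$c$ and $d$ if necessary, the segment $pc$ crosses the triangle $abd$. So
the union of $T$ and the unimodular tetrahedron $abdp$ is also triangulated
by $pc*\partial(abd)$. These three tetrahedra are empty, of volumes $1$,
$\det(v_1,w)$ and $q-\det(v_1,w)$. By induction and \eqref{Eq:Bistellar},
the union is equivalent to the bipyramid in which $T$ is replaced by $T_3$.
If $h$ is the hat at $d$, then $T^h$ contains a copy of this union. Hence
$T\equiv T^h\equiv T_3^h\equiv T_3$.

We may thus replace all tetrahedra of $P$ by unimodular ones. By
\eqref{Eq:Bistellar} and Theorem~\ref{Thm:Known}(v), $P$ is then equivalent
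to the unimodular cone over $\partial P$; similarly for $Q$. By reciprocity
\cite{Mac}, a lattice $n$-ball $A$ has $(-1)^n\ehr_A(-1)$ interior lattice
points. So $\partial P$ and $\partial Q$ have equally many vertices, and
are related by flips. A flip merely retriangulates a unit square, or the
pyramid over it. Therefore the two cones are $\Z$-homeomorphic.

It follows that $P+\lambda\cong Q+\mu$, where $\lambda$ and $\mu$ are sums
of copies of $(h_3,s)$ and $(\omega,s)$. The first of these lenses adds one
lattice point. The second adds none, but has positive volume. Hence
$\ehr_P=\ehr_Q$ forces $\lambda=\mu$.
\end{proof}

\section{Cancellation of lenses}\label{Sec:Cancel}

Let $b\in H^{n-1}$ be a $q$-point and $s$ an irrational number. We call
$I=\{b\}\times[s,s+1/q]$ a {\it needle}. It contains exactly one point of
denominator $\leq q$, and this is a $q$-point. Every neighbourhood of $I$
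contains the bodies of all spikes at $b$ with sufficiently small support.

\subsection{Points of small denominator}

\begin{lemma}\label{Lem:Germs}
Let $W$ be admissible, and let $\alpha,\beta$ be embeddings near a
$q$-point $p\in H$ into $W$. Suppose $\partial W$ has a $q$-point
$c\neq\alpha(p)$. Then for some $q$-high $\nu$, an automorphism of $W+\nu$
carries $\alpha$ to $\beta$ near $p$.
\end{lemma}

\begin{proof}
Write $\alpha\sim\beta$ for the conclusion. By Theorem~\ref{Thm:Transport},
applied in the complement of finitely many points, this is an equivalence
relation, and it is unaffected by inserting $q$-high lenses in $W$. By
Lemma~\ref{Lem:Convex} and (C1), any germ $\alpha$ at $p$ extends to an
embedding near any given needle through $p$, once $q$-high lenses have been
inserted in an arbitrarily small neighbourhood of $\alpha(p)$. The
extension lies in that enlarged neighbourhood.

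If $\alpha(p)\neq\beta(p)$, make disjoint extensions and apply
Corollary~\ref{Cor:Swap} to a spike. If $\alpha(p)=\beta(p)\in\partial W$,
compare both with a germ taking $p$ to $c$.

There remains the case of a single interior point. We may assume that
$p=(b,0)=(1/q,0,\ldots,0)$. Let $\mathcal G$ be the group of germs of
embeddings that fix $p$. Those $g\in\mathcal G$ for which
$\alpha\sim\alpha g$ for all germs $\alpha$ form a normal subgroup
$\mathcal N$. We must show that $\mathcal N=\mathcal G$.

\smallskip\noindent{\it Step} (A):
Suppose that $g$ is the identity on $\{t\geq0\}$. Choose an
orientation-preserving chart $\chi$ from a neighbourhood of $p$ in
$\{t\leq0\}$ onto a small neighbourhood of $c$ in $W$. Then $\chi g$ is
another such chart, equal to $\chi$ on $\{t=0\}$. Take an irrational
$s\in(-1/q,0)$ such that both are defined near $\{b\}\times[s,0]$. Extend
$\alpha$ near $\{b\}\times[s,s+1/q]$, away from these charts. Let $f$ be a
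spike at $b$ with small support, and put $W_0=W-_\alpha f$.

Both $W_0+_\chi f$ and $W_0+_{\chi g}f$ are obtained by attaching
$\{0\leq t\leq f(x)\}$ to $\partial W_0$ along $\chi(x,0)$. So they are the
same manifold. Their coordinates near $p$ agree for $t\geq0$, and for
$t\leq0$ they are $\chi$ and $\chi g$. Thus these coordinates differ
exactly by $g$. By Theorem~\ref{Thm:Transport}(iii), each of them
corresponds to $\alpha$ under an isomorphism with $W$. Hence
$\alpha\sim\alpha g$, and $g\in\mathcal N$.

\smallskip\noindent{\it Step} (B):
Suppose that $g$ is the identity on some open cone with apex $p$. For a
large integer $m$, the shear
\[
(x,t)\mapsto\Bigl(x,\ t+mq\sum\nolimits_i|x_i-b_i|\Bigr)
\]
takes $\{t\geq0\}$ onto a narrow cone around the direction $e_n$. By
Lemma~\ref{Lem:Directions}, an affine element of $\mathcal G$ takes a
sufficiently narrow such cone into the given one. So $g$ is conjugate to a
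germ as in Step~(A), and $g\in\mathcal N$.

\smallskip\noindent{\it Step} (C):
Every element of $\mathcal G$ agrees with an affine one on some open cone.
By Step~(B) it remains to treat the affine elements. Their linear parts
form the group
\[
\{A\in\SL_n(\Z)\mid Ae_1\equiv e_1\bmod q\},
\]
which is generated by $\Gamma(q)$ and the elementary matrices $1+E_{ij}$
with $j\neq1$. For $n\geq3$, Mennicke's congruence subgroup theorem
\cite{Men} says that $\Gamma(q)$ is generated by the conjugates of
$1+qE_{12}$ in $\SL_n(\Z)$. So the affine elements are generated by maps
$z\mapsto z+\ell(z)v$. Here $v\in\Z^n$, and $\ell$ is an integer affine
function that is constant along $v$ and vanishes at $p$. Such a map is the
product of
\[
z\mapsto z+\max(\ell(z),0)v\qquad\text{and}\qquad
z\mapsto z+\min(\ell(z),0)v,
\]
and both lie in $\mathcal N$ by Step~(B).
\end{proof}

\begin{lemma}\label{Lem:Raise}
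Let $M\approx M'$ be admissible, and suppose that $\partial M$ has points
of every denominator. Then for every $q$ there is a $q$-high $\lambda$ with
$M+\lambda\cong M'+\lambda$.
\end{lemma}

\begin{proof}
By induction, start with a $(q-1)$-high $\lambda$. Split it into lenses
having disjoint placements in both $M$ and $M'$. Suppose that one of them,
$(f,s)$, has $f(b)>0$ at a $q$-point $b$. Identifying the two sides, we get
two embeddings $\alpha,\beta$ near $\Lambda(f)$ into $W=M+\lambda$. Let $p$
be the $q$-point of the needle $I=\{b\}\times[s,s+1/q]\subseteq\Lambda(f)$.

The $q$-points of $\partial M$ survive in $W$ and differ from $\alpha(p)$.
By Lemma~\ref{Lem:Germs} we may assume, after adding $q$-high lenses to
$\lambda$, that $\alpha=\beta$ near $p$. Here Theorem~\ref{Thm:Transport}
lets us place the new lenses away from the body of $f$ on each side. Apply
Lemma~\ref{Lem:Convex} and (C2) to a thin convex neighbourhood of $I$.
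After further $q$-high insertions, away from the images of $I$, we get an
isomorphism carrying $\alpha$ to $\beta$ near $I$. Now remove from both
sides a spike $g\leq f$ at $b$ with small support.

This replaces $f$ by $f-g$, and otherwise adds only $q$-high lenses. The
sum of the values of all terms of $\lambda$ at all $q$-points has dropped
by $1/q$. After finitely many repetitions it is zero.
\end{proof}

\subsection{Finding room for small lenses}

In the next two lemmas $S=S_0\times\R$ is a stratum of $H$ of dimension
$k\geq3$, and $Y$ is a box for $S$ with sides shorter than $1$.

\begin{lemma}\label{Lem:Needle}
There is $\varepsilon>0$ with the following property. Let $I$ be a needle
over a $q$-point $b\in S_0$, where $1/q\leq\varepsilon$, and let $\beta$ be
an embedding near $I$ into a $\Z$-manifold containing $Y$. Then there is an
embedding $\gamma$ near $I$ into $Y$ with $\gamma(I)\cap\beta(I)=\emptyset$.
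\end{lemma}

\begin{proof}
Choose $V\times J$ with closure in $Y\cap S$, where $V$ is an open
$(k-1)$-cube of side $\rho$ and $J$ is an interval. As $k-1\geq2$, we can
choose $J$ so that the denominator $d$ of each of its rational points
satisfies $\rho d>2$ and $(\rho d-2)^{k-1}>d$. Let $\varepsilon=|J|/3$.
An integer shear in the $t$-direction moves $I$ to $\{b\}\times J_1$ with
$J_1\subseteq J$. We seek a $\Z$-map $G\colon J_1\to\R^{k-1}$ such that
\[
(b+G(t),t)\in(V\times J)\setminus\beta(I)\qquad(t\in J_1).
\]
The shear $(x,t)\mapsto(x+G(t),t)$, with $G$ extended slightly beyond
$J_1$, then gives $\gamma$.

Such a $G$ exists near each $t\in J_1$. If $\den(t)=d$, the possible values
of $G(t)$ give more than $d$ points of $V\times\{t\}$, all of denominator
dividing $qd$, whereas $\beta(I)$ has exactly $d$ such points. If $t$ is
irrational, the possible values are dense, and $\beta(I)$ meets
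$V\times\{t\}$ in a finite set, because it lies there on finitely many
rational lines.

Take finitely many local solutions covering $J_1$. Two consecutive ones can
be joined near an irrational $t_0$ in their overlap. Indeed, their values
at $t_0$ are joined by a path in $(V\times\{t_0\})\setminus\beta(I)$, which
is connected. Traverse this path over a very short interval around $t_0$
with rational endpoints. All denominators in this interval are large, so
rounding at the vertices of a fine regular subdivision gives a $\Z$-map
that has the required end values and still avoids $\beta(I)$.
\end{proof}

The next lemma is an analogue for lenses of \cite[Proposition~4.2]{LTT}.
Call a lens {\it $\varepsilon$-small} if $f\leq\varepsilon$ and $\supp f$
has diameter less than $1/2$. If $S$ is the interior, we consider only
interior lenses.

\begin{lemma}\label{Lem:Room}
There is $\varepsilon>0$ with the following property. Let $O\subseteq Y$ be
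open, with $(Y\setminus O)\cap S$ of measure at most $\varepsilon$. Then
there are an integer $q_0$ and a finite union $R\subseteq O$ of disjoint
compact convex polytopes, such that the following holds. If $(f,s)$ is
$\varepsilon$-small and $S_0\cap\supp f$ has no point of denominator
$\leq q_0$, then
\[
f=f'+g_1+\cdots+g_r,\qquad f',g_i\geq0,\qquad S_0\cap\supp f'=\emptyset,
\]
and there are embeddings near the bodies of the $(g_i,s)$ with disjoint
images in $R$.
\end{lemma}

\begin{proof}
Let $a$ be the measure of $Y\cap S$, and put $\varepsilon=a/(20\cdot3^k)$.
Regard $O\cap S$ as a subset of the torus $\R^k/\Z^k$. It supports a
continuous function $0\leq\varphi\leq1$ with integral greater than $a/2$.
As $m\to\infty$, the averages of $\varphi$ over the closed lines of
direction $(1,m,\ldots,m^{k-1})$ tend uniformly to this integral, as one
sees by approximating $\varphi$ by trigonometric polynomials. So, after a
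change of the free coordinates in $\SL_k(\Z)$, every vertical circle meets
$\supp\varphi$ in length greater than $a/2$.

Divide the torus into cubes of small side $\eta$, with $1/\eta\in3\Z$.
To each cube meeting $\supp\varphi$ assign a closed product
$V_i\times J_i$. The base $V_i$ has side $2\eta$ and is concentric with the
base $V_i'$ of the cube. The interval $J_i$ has length
$h=\eta/(2\cdot3^{k-1})$ and lies strictly inside the vertical side of the
cube. Choose it according to the residue modulo $3$ of the position of
$V_i'$, so that different residues receive disjoint intervals. The products
are then disjoint, and for small $\eta$ they lie in $O$. Each point of the
base torus lies in $V_i'$ for at least $a/(2\eta)$ indices $i$. If $S$ is
the boundary, thicken the products slightly in the direction $x_1$. Let $R$
be their union and take $q_0>8/h$.

Given $f$, choose a compact neighbourhood $E$ of $S_0\cap\supp f$ without
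points of denominator $\leq q_0$. By Lemma~\ref{Lem:Zmaps}(iii), some
$\Z$-map $u$ satisfies $h/4\leq u\leq h/2$ on $E$. At most one lift of each
$V_i$ from the torus meets $\supp f$, and we use that lift. Cut off $u$ to
get $\Z$-maps $0\leq u_i\leq h/2$, supported in the interior of
$V_i\cap E$ and equal to $u$ near $V_i'\cap\supp f$. Near
$S_0\cap\supp f$ we have
\[
\sum\nolimits_iu_i\geq\frac a{2\eta}\cdot\frac h4>\varepsilon\geq f .
\]
So $g_i=\min(f-g_1-\cdots-g_{i-1},\,u_i)$ gives the decomposition. Finally,
take a $\Z$-map $G_i$ with $s+G_i$ within $h/8$ of $\min J_i+h/4$ on $E$.
The shear $(x,t)\mapsto(x,t+G_i(x))$ takes $\Lambda(g_i)$ into the interior
of $V_i\times J_i$.
\end{proof}

\subsection{The cancellation theorem}

\begin{theorem}\label{Thm:Cancel}
Let $M$ and $M'$ be admissible $\Z$-manifolds of dimension $n\geq3$, and
suppose that $\partial M$ has points of every denominator. If
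$M\approx M'$, then $M\cong M'$.
\end{theorem}

\begin{proof}
For each stratum of dimension at least $3$ choose two small boxes $Y_1,Y_2$
in $M$, all with disjoint closures. Take $\varepsilon$ so small that
Lemma~\ref{Lem:Room} holds for each $Y_1$ and Lemma~\ref{Lem:Needle} for
each $Y_2$. By Lemmas~\ref{Lem:Raise} and~\ref{Lem:Zmaps}(iv),
$M+\lambda\cong M'+\lambda$ for a sum $\lambda$ of $\varepsilon$-small
lenses. Splitting them further, we place them disjointly in $M'$, and
disjointly in $M$ away from the boxes.

Let $(f,s)$ be one of them. Let $S=S_0\times\R$ be the interior if the lens
is interior, and the boundary otherwise. We show that $f$ can be replaced
by some $f'\leq f$ whose support misses $S_0$, the other lenses being
unchanged. At most two applications remove $f$, so this proves the theorem.

Identify the two sides with one manifold $W$. We have embeddings
$\alpha,\beta$ near $\Lambda(f)$ into $W$, and $\alpha(\Lambda(f))$ misses
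the boxes $Y_1,Y_2$ chosen for $S$. The set $\Lambda(f)\cap S$ has measure
at most $\varepsilon$. Apply Lemma~\ref{Lem:Room} to
$O=Y_1\setminus\beta(\Lambda(f))$, obtaining $R$ and $q_0$. Then $R$ misses
both bodies, and $W\setminus R$ is admissible.

\smallskip\noindent{\it Step} (A):
Only finitely many $b\in S_0\cap\supp f$ have denominator $q\leq q_0$.
Suppose that $f(b)>0$ for one of them. Then
$1/q\leq f(b)\leq\varepsilon$. For the needle $I=\{b\}\times[s,s+1/q]$,
Lemma~\ref{Lem:Needle} gives an embedding $\gamma$ into $Y_2$ with
$\gamma(I)$ disjoint from $\beta(I)$. It is also disjoint from $\alpha(I)$
and $R$. For a spike $g\leq f$ at $b$ with small support,
Corollary~\ref{Cor:Swap}, applied in $W\setminus R$, gives isomorphisms
\[
W-_\alpha g\ \cong\ W-_\gamma g\ \cong\ W-_\beta g
\]
that are the identity near $R$. So we may replace $f$ by $f-g$. The set $R$
still misses both bodies, and $Y_2$ still misses the first. Repeating, we
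reach $f(b)=0$ for all the points $b$ in question.

\smallskip\noindent{\it Step} (B):
If such a $b$ is still in $\supp f$, apply Theorem~\ref{Thm:Homogeneous} in
$W\setminus R$ to make $\alpha$ and $\beta$ agree near $(b,s)$. Choose
$0\leq g\leq f$, equal to $f$ near $b$ and with small support. Since
$f(b)=0$, the body $\Lambda(g)$ lies where $\alpha=\beta$. So we may again
replace $f$ by $f-g$, keeping $R$ disjoint from both bodies. After finitely
many such steps, $S_0\cap\supp f$ has no point of denominator $\leq q_0$.

\smallskip\noindent{\it Step} (C):
Write $f=f'+\sum g_i$ as in Lemma~\ref{Lem:Room}. Let $W_1$ be obtained
from $W$ by removing the copies of the $g_i$ embedded in $R$. Both $W_1$
and $W-_\alpha\sum g_i$ result from inserting $\sum(g_i,s)$ in
$W_1-_\alpha\sum g_i$, so they are isomorphic by
Theorem~\ref{Thm:Transport}. The same holds with $\beta$ in place of
$\alpha$. Hence $W-_\alpha\sum g_i\cong W-_\beta\sum g_i$, and $f$ has been
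replaced by $f'$.
\end{proof}

\section{$\Z$-homeomorphism and projective unital $\ell$-groups}
\label{Sec:Final}

\begin{proof}[Proof of Theorem~{\rm\ref{Thm:Main}}]
A $\Z$-homeomorphism preserves denominators, and hence the Ehrhart
polynomial. Conversely, suppose that $\ehr_P=\ehr_Q$. The degree $n$ of
this polynomial is the dimension of both balls. The cases $n\leq1$ are
clear.

If $n=2$, both discs have unimodular triangulations. By reciprocity they
have the same numbers of interior and of boundary vertices. By
Theorem~\ref{Thm:Known}(iv) the triangulations are related by flips, each
of which retriangulates a unit square; compare \cite{Gre}.

If $n\geq3$, then $P$ and $Q$ are admissible $\Z$-manifolds by
Lemma~\ref{Lem:Collar}, and $P\approx Q$ by Theorem~\ref{Thm:Stable}. The
boundary of $P$ contains a lattice segment, and so has points of every
denominator. Theorem~\ref{Thm:Cancel} gives $P\cong Q$.
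\end{proof}

In particular, Ehrhart-equivalent lattice polytopes have isomorphic
rational triangulations in which corresponding simplexes are unimodularly
equivalent. Passing to relative interiors gives the equidecompositions of
\cite{EHS,LTT}.

The Ehrhart polynomial of a lattice ball has constant term $1$. So the
algebraic form of Theorem~\ref{Thm:Main} is the following.

\begin{theorem}
Let $P$ and $Q$ be lattice polyhedra that are PL balls of dimension at most
$n$. The following conditions are equivalent:
\begin{itemize}
\item[(a)] the projective unital $\ell$-groups $\McN(P)$ and $\McN(Q)$ are
isomorphic;
\item[(b)] the MV-algebras of $[0,1]$-valued $\Z$-maps on $P$ and on $Q$
are isomorphic;
\item[(c)] for $m=1,\ldots,n$, the groups $\McN(P)$ and $\McN(Q)$ have the
same number of unital $\ell$-homomorphisms into $(\Z,m)$.
\end{itemize}
\end{theorem}

For a lattice polyhedron, projectivity of $\McN(P)$ means that $P$ is
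contractible \cite{Cab}. Taking $Q=[0,1]^n$, and noting that a
$\Z$-homeomorphism is PL, we obtain the corresponding description of
freeness.

\begin{corollary}
Let $P$ be a lattice polyhedron. Then $\McN(P)\cong\McN([0,1]^n)$, that is,
the MV-algebra of $P$ is free on $n$ generators, if and only if
\begin{itemize}
\item[(i)] $P$ is a PL $n$-ball, and
\item[(ii)] $\ehr_P(m)=(m+1)^n$ for $m=1,\ldots,n$.
\end{itemize}
\end{corollary}

\end{document}
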